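# Infinitely many embedded minimal hypertori in $\mathbb S^4$, and minimal hypertori of unbounded volume in $\mathbb S^5$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Carlotto and Schulz conjectured, in analogy with Lawson's conjecture, that the round $\mathbb S^4$ contains a unique embedded minimal three-torus up to congruence. We show that it contains infinitely many, and that the same holds for every sufficiently small constant mean curvature. We also show that $\mathbb S^5$ contains embedded minimal four-tori of arbitrarily large volume. So the volume of an embedded minimal hypersurface of a round sphere is not bounded in terms of its diffeomorphism type.

## 1. Introduction

In $\mathbb S^3$, topology strongly constrains embedded minimal surfaces. Brendle [B] proved Lawson's conjecture that the Clifford torus is the only embedded minimal torus. Andrews and Li [AL] classified the embedded tori of constant mean curvature (CMC). Choi and Wang [CW] bounded the area of an embedded minimal surface in terms of its genus.

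Carlotto and Schulz [CS] constructed an embedded minimal $T^3$ in $\mathbb S^4$. They also constructed an embedded minimal $T^4$ in $\mathbb S^5$, confirming a claim of Hsiang and Hsiang. They proposed the following.

**Conjecture** (Carlotto–Schulz). *Up to ambient isometry, there is a unique minimal embedding of $T^3$ in $\mathbb S^4$.*

Minimal three-tori in $\mathbb S^4$ have since been obtained by other ODE methods [FT, LW2] and by equivariant min-max [WWZ, W]. To my knowledge, none has been shown to differ from the example of [CS]. For CMC three-tori, Huang and Wei [HW] found one for each $H>0$, and Lai and Wei [LW1] found two for each small $H<0$. Hsiang [H1, H2] found infinite families of other topological types, such as $S^3$ and $S^1\times S^2$. I know of no earlier family of closed embedded minimal hypersurfaces in a round sphere with fixed topology and unbounded volume.

**Theorem A.** *There is $H_0>0$ such that, for every $H\in[-H_0,H_0]$, the sphere $\mathbb S^4$ contains infinitely many pairwise non-isometric embedded three-tori of constant mean curvature $H$. In particular, the Carlotto–Schulz conjecture is false.*

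**Theorem B.** *For every large even $k$ there is an embedded minimal hypersurface $M^{(k)}\subset\mathbb S^5$, diffeomorphic to $T^4$, such that*
$$\lim_{k\to\infty}\frac{\operatorname{Vol}(M^{(k)})}{k}=\operatorname{Vol}\Big(\mathbb S^1(\tfrac12)\times\mathbb S^3(\tfrac{\sqrt3}2)\Big).$$

**The idea.** Desingularizing an intersection by a Scherk tower of small period normally creates large topology. We avoid this with the circle action $(z_1,z_2,x_3)\mapsto(e^{it}z_1,e^{-iqt}z_2,x_3)$ on $\mathbb S^4$, for $q$ large. An invariant tower along a torus has period of order $1/q$, but its quotient contains only one period.

We take two minimal copies of $S^1\times S^2$ crossing along two tori. Their quotients are two spheres crossing along two circles. Each tower lowers the Euler characteristic of the quotient by $2$. The result is therefore $S^1\times T^2$ for every $q$. For Theorem B we use a tower with $2k+2$ wings. In the quotient, $2k$ of the wings close up as discs, which add volume but no topology.

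Gluing saddle towers goes back to Traizet [T] and Kapouleas [Kap]; see [CT] for gluing along balanced graphs in flat spaces. Weighted circle actions on $\mathbb S^4$ were used by Wang [W] in a min-max construction.

Section 2 states a gluing theorem, and Section 3 deduces Theorems A and B from it. Sections 4–7 prove the gluing theorem. Apart from standard ODE and elliptic theory, the only input is the existence of Karcher's saddle towers.

## 2. Networks and the gluing theorem

Let $d\in\{2,3\}$. For $d=2$ we work in $\mathbb S^4\subset\mathbb C^2\times\mathbb R$, with real coordinate $x_3$. For $d=3$ we work in $\mathbb S^5\subset\mathbb C^3$. Write $z_j=x_je^{i\theta_j}$ for $j\le d$. The orbit space of the torus $T^d$ is
$$Q=\{x\in\mathbb S^2:x_1,\dots,x_d\ge0\}.$$
Over its interior $Q^\circ$, the round metric is $g=g_Q+\sum_{j\le d}x_j^2\,d\theta_j^2$.

Put $W=x_1\cdots x_d$. A unit speed curve in $Q^\circ$ lifts to a minimal hypersurface exactly when it is critical for $\int W\,ds$ [HL], that is, when
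$$\nabla_{\gamma'}\gamma'=|\gamma'|^2\,\nabla\log W-\langle\nabla\log W,\gamma'\rangle\,\gamma'. \tag{2.1}$$
Let $\sigma$ be the isometry $x_3\mapsto-x_3$ if $d=2$, and $z_2\leftrightarrow z_3$ if $d=3$. It acts on $Q$ as a reflection, whose fixed curve we call the *mirror*.

A *network* is a finite connected $\sigma$-invariant graph embedded in $Q$. Its vertices lie in $Q^\circ$. Its edges solve (2.1) and are of two kinds.

- A *bridge* lies in $Q^\circ$ and joins two vertices, possibly equal. It has multiplicity $m_e=1$.
- A *leg* runs through $Q^\circ$ from a vertex to an interior point of a side $\{x_j=0\}$ with $2\le j\le d$, and its lift is smooth. This outer endpoint is not counted as a vertex. A leg has an integer multiplicity $m_e=m_{\sigma e}\ge1$.

The lift $E=E_e$ of an edge is a compact minimal hypersurface with boundary, on which $x_1>0$. Its Jacobi operator is $L_E=\Delta+V$, where $V=|A|^2+d+1$.

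Fix a unit normal $\nu_e$ on each edge. A *Jacobi field of the network* consists of vectors $p_P\in T_PQ$ at the vertices $P$, and smooth $T^d$-invariant normal fields $J_e\nu_e$ with $L_{E_e}J_e=0$. At each vertex we require
$$J_e(P)=\langle p_P,\nu_e\rangle,\qquad \sum m_e\big(\partial_sJ_e+\langle p_P,v\rangle\,\partial_{\nu_e}\log W\big)\nu_e=0. \tag{2.2}$$
Here the sum is over the ends of edges at $P$, $v$ is the outgoing unit tangent, and $s$ is arclength from $P$. By (2.1), this sum is the first variation of $\sum m_ev$.

A network is *admissible* if it satisfies the following conditions.

- **(N1)** At each vertex, the outgoing unit tangents, repeated with multiplicity, are even in number and sum to zero. The convex polygon having them as edges is neither a segment nor a parallelogram with two sides of length $1$ and two of length at least $2$.
- **(N2)** Each leg with $m_e>1$ lifts to a hypersurface that is strictly stable for the Dirichlet problem.
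- **(N3)** No edge lies in the mirror.
- **(N4)** Every $\sigma$-invariant Jacobi field of the network is zero.

**Theorem 2.1.** *Consider an admissible network with first Betti number $\mathfrak g$. If $d=3$, assume that the legs ending on $\{x_2=0\}$ have even total multiplicity. Let $S_{\mathfrak g}$ be the closed orientable surface of genus $\mathfrak g$.*

1. *For each large integer $q$ there is an embedded minimal hypersurface $M_q\subset\mathbb S^{d+2}$ diffeomorphic to $T^{d-1}\times S_{\mathfrak g}$. As $q\to\infty$, we have $\max_{M_q}|A|\to\infty$ and $\operatorname{Vol}(M_q)\to\sum_e m_e\operatorname{Vol}(E_e)$.*
2. *If all multiplicities are $1$, there is $H_0>0$ with the following property. For $|H|\le H_0$ and all large $q$, there is an embedded $T^{d-1}\times S_{\mathfrak g}$ of constant mean curvature $H$, and $\max|A|\to\infty$ as $q\to\infty$.*

## 3. Two networks

Let $r$ be the distance in $Q$ from $(0,0,1)$ if $d=2$, and from $(1,0,0)$ if $d=3$. Write the other two coordinates, in order, as
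$$\sin r\cos(\vartheta+\tfrac\pi4),\qquad \sin r\sin(\vartheta+\tfrac\pi4),\qquad |\vartheta|\le\tfrac\pi4 .$$
With $\xi=\log\tan(r/2)$ we have $g_Q=\operatorname{sech}^2\xi\,(d\xi^2+d\vartheta^2)$. In terms of Euclidean arclength in the $(\xi,\vartheta)$-plane, (2.1) becomes
$$\dot\xi=\cos\alpha,\qquad\dot\vartheta=\sin\alpha,\qquad\dot\alpha=-2\tan2\vartheta\cos\alpha-a(\xi)\sin\alpha . \tag{3.1}$$
Here $a=3\cos r=-3\tanh\xi$ if $d=2$, and $a=4\cos r-1/\cos r$ if $d=3$. In both cases $a$ is decreasing, tends to $3$ as $\xi\to-\infty$, and has a single zero $\xi_0$.

The function $I=\cos\alpha\cos2\vartheta$ satisfies
$$\dot I=a\sin^2\alpha\cos2\vartheta .$$
So once $I>0$ at a point with $\xi<\xi_0$, the curve continues in $Q^\circ$ as a graph over $\xi$ until it crosses $\xi=\xi_0$.

We call (3.1) with $a\equiv3$ the *limit system*. By LaSalle's principle, its solutions with $I>0$ satisfy $(\vartheta,\alpha)\to(0,0)$. The nonzero ones spiral, because the linearization
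$$\mathsf M_\infty=\begin{pmatrix}0&1\\-4&-3\end{pmatrix}$$
has eigenvalues $(-3\pm i\sqrt7)/2$.

Curves meeting a wall $\vartheta=\pm\pi/4$ orthogonally are, near the wall, graphs $\xi(\vartheta)$ solving
$$\frac{\xi'\cos2\vartheta}{\sqrt{1+\xi'^2}}=\int_{\pm\pi/4}^{\vartheta}\frac{a(\xi)\cos2\vartheta}{\sqrt{1+\xi'^2}}\,d\vartheta . \tag{3.2}$$
This is a standard singular initial value problem (cf. [H1]). By the contraction principle it has a unique local solution for each value of $\xi(\pm\pi/4)$. The solution has a smooth lift, and it depends smoothly on that value and on parameters in $a$.

### 3.1. Proof of Theorem A

Here $d=2$, and the mirror is $\xi=\xi_0=0$. Let $\gamma_\Lambda$ be the solution leaving the wall $\{x_2=0\}$ at $(\xi,\vartheta)=(-\Lambda,-\pi/4)$, where $\Lambda>0$. By (3.2), $I>0$ immediately. So $\Theta_\Lambda=(\vartheta,\alpha)$ is a nowhere vanishing function of $\xi\in(-\Lambda,0]$. Shooting arguments of the following kind go back to Hsiang [H1, H2]. We need nondegeneracy as well, so we give the proof.

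**Lemma 3.1.** *As $\Lambda\to\infty$, $\Theta_\Lambda\to0$ uniformly on compact subsets of $(-\infty,0]$. There are arbitrarily large $\Lambda$ with $\alpha_\Lambda(0)=0$ and $\partial_\Lambda\alpha_\Lambda(0)\ne0$.*

*Proof.* The equation is
$$\Theta'=(\tan\alpha,\,-2\tan2\vartheta-a\tan\alpha)=\mathsf M(\xi)\Theta+O(|\Theta|^3),\qquad \mathsf M=\begin{pmatrix}0&1\\-4&-a\end{pmatrix}.$$
The difference $\mathsf M-\mathsf M_\infty$ is integrable on $(-\infty,0]$, and $e^{\xi(\mathsf M_\infty+3/2)}$ is bounded on $\mathbb R$. By Gronwall's inequality, the fundamental matrix $\Psi$ of $\mathsf M$ with $\Psi(0)=\mathrm{Id}$ satisfies
$$|\Psi|\le Ce^{-3\xi/2},\qquad|\Psi^{-1}|\le Ce^{3\xi/2}\qquad(\xi\le0). \tag{3.3}$$

In the variable $\xi+\Lambda$, the initial value problem depends smoothly on the parameter $e^{-2\Lambda}$, up to and including the value $0$. At that value we get a nonzero solution $\Theta_\infty$ of the limit system. Fix $\ell$ so large that $\delta=|\Theta_\infty(\ell)|$ is small, and put $\xi_1=\ell-\Lambda$. As $\Lambda\to\infty$,
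$$\Theta_\Lambda(\xi_1)\to\Theta_\infty(\ell),\qquad(\partial_\Lambda\Theta_\Lambda)(\xi_1)\to\Theta_\infty'(\ell)=\mathsf M_\infty\Theta_\infty(\ell)+O(\delta^3).$$
The matrix $\mathsf M_\infty$ has no real eigenvector. So for large $\Lambda$ these two vectors have comparable lengths, and their angle is bounded away from $0$ and $\pi$, with constants independent of $\delta$. By (3.3), the same holds after applying $\Psi(\xi_1)^{-1}$.

Variation of constants and a continuity argument give
$$|\Theta_\Lambda(\xi)|\le C\delta e^{-3(\xi-\xi_1)/2}\quad\text{on }[\xi_1,0],$$
which proves the first assertion. On this interval, $\Theta_\Lambda$ and $\partial_\Lambda\Theta_\Lambda$ solve linear systems with matrices $\mathsf M+O(|\Theta_\Lambda|^2)$, and $\int|\Theta_\Lambda|^2\le C\delta^2$. By (3.3), the vectors $\Psi^{-1}\Theta_\Lambda$ and $\Psi^{-1}\partial_\Lambda\Theta_\Lambda$ change by a relative amount $O(\delta^2)$ between $\xi_1$ and $0$. For small $\delta$ and all large $\Lambda$, it follows that
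$$|\det(\Theta_\Lambda(0),\partial_\Lambda\Theta_\Lambda(0))|\ge c\,|\Theta_\Lambda(0)|^2>0 .$$
Thus $\Theta_\Lambda(0)$ turns about the origin with angular speed at least $c$. It therefore crosses the axis $\alpha=0$ transversally for arbitrarily large $\Lambda$. ∎

Fix a large such $\Lambda$. Let $\gamma$ be the union of $\gamma_\Lambda|_{\xi\le0}$ and its mirror image. This is a smooth embedded solution with both ends on $\{x_2=0\}$.

The invariant Jacobi fields on its lift that are smooth at the initial wall form a one-dimensional space, spanned by $J=\operatorname{sech}\xi\,\cos\alpha\;\partial_\Lambda\vartheta_\Lambda$. Since $J'(0)=\partial_\Lambda\alpha_\Lambda(0)\neq0$, no nonzero invariant Jacobi field on the lift of $\gamma$ is $\sigma$-invariant.

The arc $\gamma_C=\{x_1=1/\sqrt3\}$ also has both ends on $\{x_2=0\}$. It lifts to the Clifford hypersurface $\mathbb S^1(\sqrt{1/3})\times\mathbb S^2(\sqrt{2/3})$, whose Jacobi operator is $\Delta+6$. The eigenvalues of $-\Delta$ on $T^2$-invariant functions are $\frac32l(l+1)=0,3,9,\dots$. So this hypersurface has no nonzero invariant Jacobi field.

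Where $\operatorname{sech}\xi<1/2$, the arc $\gamma$ has $x_1<1/\sqrt3$. On the rest of $\gamma$, the function $x_1$ is $C^1$-close to $\operatorname{sech}\xi/\sqrt2$ by Lemma 3.1. Hence $\gamma$ meets $\gamma_C$ in exactly two points, transversally.

The union $\gamma\cup\gamma_C$ is a network with two vertices, two bridges and four legs, all of multiplicity one. It has $\mathfrak g=1$. The polygons in (N1) are rhombi, and (N2) and (N3) are clear.

At each crossing the normals of the two arcs are linearly independent. Thus (2.2) says that the $J_e$ join in a $C^1$ way along each arc. A $\sigma$-invariant Jacobi field of the network therefore has all $J_e=0$. The first equation in (2.2) then gives $p=0$. This proves (N4).

Theorem 2.1(2) now gives embedded CMC three-tori with $\max|A|\to\infty$. By the Gauss equation, the minima of their scalar curvatures tend to $-\infty$. So infinitely many of them are pairwise non-isometric. ∎

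### 3.2. Proof of Theorem B

Here $d=3$, and the mirror is $\vartheta=0$. The line $\xi=\xi_0$, where $r=\pi/3$, lifts to $\mathcal C=\mathbb S^1(\frac12)\times\mathbb S^3(\frac{\sqrt3}2)$. Since $a'(\xi_0)=-6$, the Jacobi equation along this line is
$$(J'\cos2\vartheta)'+6J\cos2\vartheta=0 . \tag{3.4}$$

**The legs.** The function $\sin2\vartheta$ solves (3.4) with $8$ in place of $6$. It is smooth on $\mathcal C$, positive for $\vartheta>0$, and zero at $\vartheta=0$. Hence the half $\mathcal C\cap\{\vartheta\ge0\}$ is strictly stable.

Let $K$ be the solution of (3.4) that is regular at $\pi/4$, with $K(\pi/4)=1$. Strict stability gives $K>0$ on $[0,\pi/4]$. Integrating (3.4) then gives $K'(0)>0$.

By the inverse function theorem, for $b$ near $\xi_0$ there is a strictly stable leg $\xi=\xi_b(\vartheta)$, $0\le\vartheta\le\pi/4$, with $\xi_b(0)=b$. It depends smoothly on $b$, and $\partial_b\xi_b=K/K(0)$ at $b=\xi_0$. Let $c_{\rm leg}(b)$ be the value of $\cos\alpha$ for its outgoing tangent at $(b,0)$. Then
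$$c_{\rm leg}(\xi_0)=0,\qquad c_{\rm leg}'(\xi_0)=K'(0)/K(0)>0 . \tag{3.5}$$
For $b$ slightly larger than $\xi_0$ we have $\xi_b>\xi_0$, so $a<0$ along the leg. By (3.2), $\xi_b$ is then strictly increasing.

**The loop.** For $h<\xi_0$, solve (3.1) with initial data $(h,0,\pi/2)$. Then $I>0$ immediately, so $\xi$ increases until the curve crosses $\xi=\xi_0$ transversally. All zeros of $\vartheta$ are simple, because the mirror is itself a solution.

Let $\mathcal S$ be the set of $h<\xi_0$ for which the curve returns to the mirror no later than it reaches $\xi=\xi_0$. By continuous dependence, $\mathcal S$ is closed in $(-\infty,\xi_0)$. It contains all very negative $h$, because the corresponding solution of the limit system spirals.

We claim that $\mathcal S$ contains no $h$ close to $\xi_0$. Let $J$ solve (3.4) with $J(0)=1$ and $J'(0)=0$. If $J$ stayed positive on $(0,\pi/4)$, then $J'\cos2\vartheta$ would be negative and decreasing. This would force $J\to-\infty$ at $\pi/4$. So $J$ changes sign. As $h\uparrow\xi_0$, the curve is the graph
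$$\xi=\xi_0-(\xi_0-h)\big(J(\vartheta)+o(1)\big)$$
over any given compact subinterval of $[0,\pi/4)$. It therefore reaches $\xi_0$ while $\vartheta$ is still increasing, which proves the claim.

Let $h_*=\max\mathcal S$. For $h$ near $h_*$, the curve has a first return point $(b(h),0)$ on the mirror, and $\cos\alpha>0$ after the start, up to and including the return. Let $c_{\rm loop}(h)\in(0,1)$ be the value of $\cos\alpha$ at the return. Both $b$ and $c_{\rm loop}$ are real analytic in $h$.

By maximality, $b(h)>\xi_0$ for $h>h_*$, and hence $b(h_*)=\xi_0$. With (3.5) this gives
$$f(h):=\frac{c_{\rm leg}(b(h))}{c_{\rm loop}(h)}=(h-h_*)^j\,f_0(h),$$
where $j\ge1$ and $f_0$ is smooth and positive near $h_*$. So for every large $k$ there is $h_k>h_*$ with
$$f(h_k)=1/k,\qquad f'(h_k)>0,\qquad h_k\to h_* .$$

**The network.** For $h$ slightly larger than $h_*$, take one vertex $P=(b(h),0)$. The arc from $(h,0)$ to $P$ and its mirror image form a bridge from $P$ to itself. Add the leg $\xi_{b(h)}$ and its mirror image, each with multiplicity $k$. Apart from $P$, the bridge lies in $\{\xi<b(h)\}$ and the legs lie in $\{\xi>b(h)\}$. So this is an embedded network with $\mathfrak g=1$.

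The sum of the outgoing tangents at $P$ points along the mirror and has signed length
$$2k\,c_{\rm leg}-2c_{\rm loop}=2c_{\rm loop}\cdot(kf(h)-1). \tag{3.6}$$
This has a simple zero at $h=h_k$, and we fix that value. The polygon at $P$ is a kite with consecutive sides $k,1,1,k$. Thus (N1)–(N3) hold.

To prove (N4), take a $\sigma$-invariant Jacobi field. On the bridge it is even about the midpoint. So it equals $\mu$ times the normal variation produced by changing $h$, for some $\mu\in\mathbb R$. Subtract $\mu$ times the $h$-variation of the whole network.

The difference still satisfies the first equation in (2.2), and it vanishes on the bridge. The two normals of the bridge at $P$ are independent, so the difference does not move $P$. By strict stability it also vanishes on the legs. The given field is thus $\mu$ times the $h$-variation. The second equation in (2.2) now says that $\mu$ times the derivative of (3.6) is zero. Hence $\mu=0$.

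For even $k$, Theorem 2.1(1) gives embedded minimal four-tori. Let $M^{(k)}$ be one whose volume is within $1$ of $\sum m_e\operatorname{Vol}(E_e)$. As $k\to\infty$, the bridge has bounded volume and the two legs converge to the two halves of $\mathcal C$. Theorem B follows. ∎

## 4. Saddle towers

Let $v_1,\dots,v_{2n}\in\mathbb R^2$ be unit vectors as in (N1). Over the corresponding polygon there is a minimal graph with boundary values alternately $\pm\infty$ on the unit edges. It is unique up to an additive constant [JS, PT]. Its conjugate surface extends by reflection to Karcher's *saddle tower* $\mathcal T\subset\mathbb R^2\times(\mathbb R/2\pi\mathbb Z)$. We use coordinates $(Y,\varphi)$ on this space and call $\varphi$ vertical. The following facts are known ([Kar, PT]; see the summary in [CT, §2]).

- **(T1)** $\mathcal T$ is a nonflat, properly embedded minimal surface. It is conformally a sphere with $2n$ punctures, across which its Gauss map $N$ extends. It is invariant under $\varphi\mapsto-\varphi$. The half $\mathcal T^+=\mathcal T\cap\{0\le\varphi\le\pi\}$ is a closed disc with the punctures on its boundary. The vertical component $N_\varphi$ vanishes on the boundary of this disc and nowhere inside.
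- **(T2)** The $j$-th end is a graph $Y=sv_j+(\beta_j+\eta_j(s,\varphi))v_j^\perp$ for large $s$. Here $\beta_j$ is a constant, and $\eta_j$ and all its derivatives are $O(e^{-s})$.

We need three further properties.

**(T3)** *If $v_i=v_j$ and $i\ne j$, then $\beta_i\ne\beta_j$.*

By embeddedness we may assume that the difference $D$ of the two graph functions is positive. It is bounded, and it solves a linear equation with no zeroth order term whose coefficients differ from those of the Laplacian by $O(e^{-s})$. For $s\ge R$ with $R$ large, $s-e^{-s/2}$ is a supersolution. Apply the minimum principle to $D+\delta(s-e^{-s/2})$ and let $\delta\downarrow0$. This gives $D\ge\min_{s=R}D>0$, which proves (T3).

**(T4)** *Suppose a reflection $\sigma$ of $\mathbb R^2$ preserves the list $(v_j)$ and fixes no $v_j$. Then a horizontal translate of $\mathcal T$ is invariant under $(Y,\varphi)\mapsto(\sigma Y,\varphi)$.*

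Indeed, the polygon is symmetric about a line that is perpendicular to the axis of $\sigma$ and passes through two vertices. This symmetry exchanges the boundary values $+\infty$ and $-\infty$. By uniqueness, the graph contains a horizontal segment over that line. The conjugate surface is therefore symmetric in a plane perpendicular to the segment, which proves (T4).

The third property is proved with conjugate Jacobi fields, following the idea of Cosín and Ros [CR].

**Lemma 4.1.** *A bounded Jacobi field $U$ on $\mathcal T$ that is even in $\varphi$ equals $N\cdot e$ for a constant horizontal vector $e$.*

*Proof.* In conformal coordinates the Jacobi equation is $\Delta U+|\nabla N|^2U=0$, so $U$ extends smoothly across the punctures. The map $N$ solves the same equation. Hence $*(U\,dN-N\,dU)$ is closed, and on the closed disc $\overline{\mathcal T^+}$ it equals $dF$ for some $\mathbb R^3$-valued $F$. Direct computation gives $N\cdot\Delta F=0$ and $\nabla F\cdot\nabla N=0$. So $F\cdot N$ is a Jacobi field.

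Both $U$ and the horizontal part of $N$ are even. Hence the horizontal part of $F$ is constant along the boundary of the disc, and we normalize it to be zero. Then $F\cdot N$ vanishes on the boundary. By (T1), $N_\varphi$ is a first Dirichlet eigenfunction, so $F\cdot N$ is a multiple of $N_\varphi$. After subtracting a vertical constant from $F$, we have $F\cdot N=0$. Differentiating this gives $F\cdot dN=*dU$.

Since $N$ is conformal, $*dN=\kappa\,N\times dN$ for a fixed sign $\kappa$. Put $e=UN+\kappa\,N\times F$. Then
$$\kappa\,N\times dF=-U\,dN,\qquad\kappa\,dN\times F=(F\cdot *dN)\,N=-N\,dU .$$
So $de=0$, and $U=N\cdot e$. Evenness forces $e$ to be horizontal. ∎

## 5. The approximate solution

Fix a network as in Theorem 2.1. From now on, constants $c,C$ are independent of $q$. Put
$$\varepsilon=1/q,\qquad\varphi=q\theta_1+\theta_2+\dots+\theta_d,\qquad G_q=\ker\varphi\subset T^d .$$
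Then $G_q\cong T^{d-1}$. Let $\Gamma_q$ be the group generated by $G_q$, $\sigma$ and complex conjugation. Note that $\sigma$ preserves $\varphi$, while conjugation reverses it.

### 5.1. Construction

Equation (2.1) is the geodesic equation of an affine connection. Its exponential map at a vertex $P$ gives smooth coordinates $y\in T_PQ$, $|y|<4r_0$, in which the edges are unit speed rays. We fix $r_0$ small.

Along each edge choose tubular coordinates $(s,t)$ in which the edge is $\{t=0\}$ and $s$ is its arclength. At an end with direction $v$ we require $(s,t)=(y\cdot v,\,y\cdot v^\perp)$, after measuring $s$ from that end and adjusting the sign of $t$. Near the outer end of a leg we use the normal exponential map. Let $E_R$ be the part of $E$ where $s\ge R\varepsilon$, with $s$ measured from each end that lies at a vertex.

At $P$ take the tower $\mathcal T_P$ of the outgoing tangents, and put $\lambda=\varepsilon x_1(P)\le\varepsilon$. By (N3) and (T4), all these choices can be made $\sigma$-equivariantly. Let $\chi(s)$ be a cutoff equal to $1$ for $s\le2r_0$ and to $0$ for $s\ge3r_0$.

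Over $\{|y|\le r_0\}$, define $\Sigma_q$ by the condition $(y/\lambda,\varphi)\in\mathcal T_P$. Continue the ends of the towers as graphs over the edges:

- along a leg, continue each of the $m_e$ corresponding ends as $t=\lambda\beta_j+\lambda\chi(s)\eta_j(s/\lambda,\varphi)$;
- along a bridge, use $t=\lambda\chi(s)\big(\beta_j+\eta_j(s/\lambda,\varphi)\big)$ near each end, and $t=0$ in between.

For a large fixed $R_0$, we call these graphs over $E_{R_0}$ the *wings*. By (T3), distinct wings over the same leg are at distance at least $c\varepsilon$. So for large $q$, $\Sigma_q$ is a closed, connected, embedded, $\Gamma_q$-invariant hypersurface. It misses the connected invariant set $\{z_1=0\}$. Hence $\Gamma_q$ preserves each side of $\Sigma_q$, and so preserves its unit normal $\nu$.

**Lemma 5.1.** *$\Sigma_q$ is diffeomorphic to $T^{d-1}\times S_{\mathfrak g}$.*

*Proof.* Let $\mathcal K=\{z_1=0\}$ if $d=2$, and $\mathcal K=\{z_1=0\}\cup\{z_2=z_3=0\}$ if $d=3$. The coefficients of $\theta_2,\dots,\theta_d$ in $\varphi$ equal $1$, so $G_q$ acts freely outside $\mathcal K$. Thus $\Sigma_q$ is a principal $T^{d-1}$-bundle over a closed orientable surface $S$.

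Each vertex contributes to $S$ a sphere with one hole for each end of its tower. Each bridge contributes an annulus. Each wing over a leg is a copy of $T^{d-1}\times D^2$ and contributes a disc. So the Euler characteristic of $S$ is $2\,\#\{\text{vertices}\}-2\,\#\{\text{bridges}\}=2-2\mathfrak g$.

The set $\mathcal K$ lies on one side of $\Sigma_q$. For $d=2$ this holds because $\mathcal K$ is connected. For $d=3$, the path $(\cos t,0,\sin t)$, $0\le t\le\pi/2$, joins its two components. This path crosses $\Sigma_q$ transversally, once for each wing ending on $\{x_2=0\}$, and so an even number of times.

Let $\Omega$ be the closure of the other side. Then $\Omega/G_q$ is a compact oriented three-manifold with boundary $S$, and the bundle extends over it. Its Chern numbers on $S$ therefore vanish, so it is trivial. ∎

### 5.2. Norms and the error

Let $\rho=\varepsilon+|y|$ where $|y|\le r_0$, and $\rho=\varepsilon+r_0$ elsewhere. Put
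$$w=1+\varepsilon^{-1}e^{-\rho/2\varepsilon}.$$
Note that $\varepsilon w\le2$, and that $\int w\,ds\le C$ along each edge.

For a tensor $f$, let $|f|_*(z)=\sup|f|+\varepsilon^{1/2}[f]_{C^{1/2}}$, computed on the intrinsic ball of radius $c\varepsilon$ about $z$, with $c$ small and fixed. Let $\mathcal X$ and $\mathcal Y$ be the spaces of $\Gamma_q$-invariant functions on $\Sigma_q$ of class $C^{2,1/2}$ and $C^{0,1/2}$, with norms
$$\|u\|_{\mathcal X}=\sup\big(\rho^{-1}|u|+|\nabla u|+w^{-1}|\nabla^2u|_*\big),\qquad\|f\|_{\mathcal Y}=\sup w^{-1}|f|_* .$$
We use the same expressions on subsets of $\Sigma_q$ and on $E_R$.

By (T2), each wing is the graph of a function $f_0+f_1$, where $f_1$ collects the terms containing $\eta_j$, and
$$|\nabla^jf_0|\le C_j\varepsilon,\qquad|\nabla^jf_1|\le C_j\varepsilon^{1-j}e^{-\rho/\varepsilon}. \tag{5.1}$$
Near a vertex use the local coordinates $Y=y/\lambda$, $\varphi$, and $\tau_j=x_j(P)\theta_j/\lambda$ for $2\le j\le d$. In these coordinates
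$$\lambda^{-2}g=(g_Q)_{ab}(\lambda Y)\,dY^adY^b+\frac{x_1^2}{x_1(P)^2}\Big(d\varphi-\lambda\sum_{j\ge2}\frac{d\tau_j}{x_j(P)}\Big)^2+\sum_{j\ge2}\frac{x_j^2}{x_j(P)^2}\,d\tau_j^2 . \tag{5.2}$$
The coefficients differ from the Euclidean ones by $O(\lambda(1+|Y|))$, and their derivatives are $O(\lambda)$. In the same coordinates $\Sigma_q$ is $\mathcal T_P\times\mathbb R^{d-1}$. It follows that $(\Sigma_q,\varepsilon^{-2}g)$ has uniformly bounded geometry, and
$$|\nabla^jA|\le C_j\big(1+\varepsilon^{-1-j}e^{-\rho/\varepsilon}\big). \tag{5.3}$$

**Lemma 5.2.** $\|H_{\Sigma_q}\|_{\mathcal Y}\le C\varepsilon$.

*Proof.* Where $|Y|$ is bounded, (5.2) shows that the rescaled mean curvature is $O(\lambda)$. So $|H|_*\le C$ there.

On a wing, the graph of $f_0$ has $|H|_*\le C\varepsilon$, because $E$ is minimal. For $s\le2r_0$, the graphs of $f_0$ and $f_0+f_1$ are both minimal for the Euclidean metric in $(Y,\varphi,\tau)$. By (5.2) and (T2), their mean curvatures for $\lambda^{-2}g$ therefore differ by $O(\lambda(1+|Y|)e^{-|Y|})$, and the same holds for derivatives. For $s\ge2r_0$, the effect of $f_1$ is exponentially small in $q$. Altogether
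$$|H|_*\le C\big(\varepsilon+(\rho/\varepsilon)e^{-\rho/\varepsilon}\big)\le C\varepsilon w .\qquad∎$$

### 5.3. Deformations

Let $\mathcal P$ be the space of $\sigma$-invariant families $p=(p_P)\in\bigoplus_PT_PQ$. Choose $\sigma$-invariant vector fields $Z_p$ on $Q$, linear in $p$ and supported near the vertices, such that
$$Z_p(P)=p_P,\qquad\nabla Z_p(P)=\langle p_P,\nabla\log x_1\rangle\,\mathrm{Id}. \tag{5.4}$$
The second condition matches the horizontal size of a displaced tower to its new period.

Lift $Z_p$ to the sphere, keeping the $\theta_j$ fixed, and let $\Phi_p$ be its time-one flow. For $(u,p)\in\mathcal X\times\mathcal P$ put
$$F_{u,p}(z)=\Phi_p\Big(\frac{z+u\nu}{|z+u\nu|}\Big),\qquad z\in\Sigma_q .$$
Let $\mathcal H(u,p)=g_F^{ij}\langle\nabla^2_{ij}F,\nu_F\rangle$ be the mean curvature of $F=F_{u,p}$.

**Lemma 5.3.** *On a ball about $0$ in $\mathcal X\times\mathcal P$ of radius independent of $q$, the map $F_{u,p}$ is an immersion. On this ball, $\mathcal H$ is a $C^2$ map into $\mathcal Y$ whose first and second derivatives are bounded independently of $q$.*

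*Proof.* By (5.3), $\rho|A|_*\le C$ and $|A|_*+\rho|\nabla A|_*\le Cw$. Regarding $u\nu$ as a map into $\mathbb R^{d+3}$, we get
$$|u\nu|_*+|\nabla(u\nu)|_*\le C\|u\|_{\mathcal X},\qquad|\nabla^2(u\nu)|_*\le Cw\|u\|_{\mathcal X}. \tag{5.5}$$
The inclusion map satisfies $|\nabla^2z|_*\le Cw$.

The mean curvature is an affine function of $\nabla^2(z+u\nu)$. Its coefficients are fixed smooth functions of $p$ and of the $1$-jet of $z+u\nu$. For small $(u,p)$, these arguments stay in a fixed compact set on which $F$ is an immersion. Since $|f_1f_2|_*\le|f_1|_*|f_2|_*$, the bounds follow by differentiating this expression. ∎

Write $D\mathcal H(0,0)(u,p)=Lu+Bp$, where $L=\Delta+|A|^2+d+1$. By Lemma 5.3, $\|Bp\|_{\mathcal Y}\le C|p|$. We need two limits of $B$ as $q\to\infty$.

Away from the vertices each wing converges smoothly to $E$, so there
$$Bp\to L_E\langle Z_p,\nu\rangle . \tag{5.6}$$

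On bounded sets of the coordinates $(Y,\varphi,\tau)$, equations (5.2) and (5.4) give the smooth convergence
$$\lambda^{-2}\mathcal L_{Z_p}g\to2c_1(|dY|^2+d\varphi^2)+2\sum_{j\ge2}c_j\,d\tau_j^2,\qquad c_j=\langle p_P,\nabla\log x_j\rangle .$$
This variation of the flat metric keeps $\mathcal T_P\times\mathbb R^{d-1}$ minimal. Hence
$$\lambda Bp\to0\quad\text{smoothly on compact subsets of }\mathcal T_P . \tag{5.7}$$

## 6. The linear estimate

**Lemma 6.1.** *There is a constant $C$, independent of $R\ge R_0$, such that for all large $q$ (depending on $R$) and every $G_q$-invariant $u\in C^{2,1/2}(E_R)$,*
$$\|u\|_{\mathcal X(E_{R+1})}\le C\Big(\|L_Eu\|_{\mathcal Y(E_R)}+\sup_{E_R}|u|+e^{R/2}\varepsilon^{-1}\sup_{\partial E_R}|u|\Big).$$

*Proof.* Normalize the bracket to be $1$, and put $f=L_Eu$. Write $u=\bar u+u^\perp$, where the bar denotes the average over $T^d$. Averaging commutes with $L_E$.

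*The average.* It solves $(W\bar u')'=W(\bar f-V\bar u)$, and $|\bar f-V\bar u|\le Cw$. On a bridge, $W$ is bounded below, and $|\bar u'|\le C$ at some point by the mean value theorem. On a leg, we integrate from the outer end, where $W$ vanishes simply. Near that end this bounds $|\bar u'|$ by $C$ times the distance to the end.

Since $\int w\,ds\le C$, in both cases we obtain $|\nabla\bar u|\le C$ and $|\nabla^2\bar u|\le Cw$. The boundary bound then gives $|\bar u|\le C\rho$. On balls of radius comparable to $\varepsilon$, apply the Schauder estimate to $\bar u$ minus its first order Taylor polynomial in normal coordinates. This gives $|\nabla^2\bar u|_*\le Cw$ on $E_{R+1}$.

*The remainder.* Let $U(s)$ be the root mean square of $u^\perp$ over the $T^d$-orbit at $s$. At the outer end of a leg, $G_q$ is transitive on the orbit, so $U=0$ there. On the other orbits, $u^\perp$ contains only the Fourier modes $e^{ij\varphi}$ with $j\neq0$, and $|\nabla\varphi|\ge q$. Computing $\Delta U^2$ and using Cauchy–Schwarz, we find that where $U>0$,
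$$\Delta U\ge(q^2-V)U-2w\ge\tfrac34q^2U-2w .$$

Let $\tilde w=1+\varepsilon^{-1}\sum\chi(s)e^{-s/2\varepsilon}$, summed over the ends of the edge that lie at vertices. This function is comparable to $w$, and $\Delta\tilde w\le\frac12q^2\tilde w$ for large $q$. On $\partial E_R$ we have $U\le2\varepsilon^2\tilde w$. For a large constant $C$, the function $U-C\varepsilon^2\tilde w$ therefore has no positive maximum. Hence $U\le C\varepsilon^2w$.

The mean square of $u^\perp$ over any $\theta_1$-arc of angle $2\pi\varepsilon$ equals $U^2$. So its root mean square over balls of radius comparable to $\varepsilon$ is at most $C\varepsilon^2w$. Interior estimates give
$$|u^\perp|+\varepsilon|\nabla u^\perp|+\varepsilon^2|\nabla^2u^\perp|_*\le C\varepsilon^2w\quad\text{on }E_{R+1}.$$
Since $\varepsilon w\le2$ and $\varepsilon\le\rho$, the lemma follows. ∎

Identify each wing with $E_{R_0}$ through its graph. By (5.1), the norms on the two are uniformly equivalent. Also by (5.1), the coefficient of $\nabla^{2-j}$ in $L-L_E$ has $|\cdot|_*$-norm at most $C(\varepsilon+\varepsilon^{-j}e^{-\rho/\varepsilon})$, for $j=0,1,2$. Therefore
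$$\|(L-L_E)u\|_{\mathcal Y(E_R)}\le C(\varepsilon+Re^{-R/2})\|u\|_{\mathcal X}. \tag{6.1}$$

Orient each tower in agreement with $\nu$. Fix a compactly supported function $\zeta(|Y|)\ge0$ that is not identically zero on any $\mathcal T_P$. Near $P$, an invariant function is a function on $\mathcal T_P$. So we can define $\Pi:\mathcal X\to\mathcal P$ by
$$(\Pi u)_P=\int_{\mathcal T_P}\zeta\,\frac u\lambda\,N^{\rm hor},$$
where $N^{\rm hor}$ is the horizontal part of $N$.

**Proposition 6.2.** *For large $q$, the operator*
$$\mathcal X\times\mathcal P\to\mathcal Y\times\mathcal P,\qquad(u,p)\mapsto(Lu+Bp,\ \Pi u)$$
*is invertible, and its inverse is bounded independently of $q$.*

*Proof.* The operator is a compact perturbation of the isomorphism $(\Delta-1)\oplus\mathrm{Id}$. So it suffices to prove a uniform lower bound. Suppose that, along a sequence $q\to\infty$,
$$\|u_q\|_{\mathcal X}+|p_q|=1,\qquad\|Lu_q+Bp_q\|_{\mathcal Y}+|\Pi u_q|\to0 .$$
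We pass to subsequences freely, and assume $p_q\to p$.

*Step 1: the limit on a tower.* By (5.2), (5.7) and Schauder estimates, $u_q/\lambda$ converges in $C^{2,1/2}_{\rm loc}(\mathcal T_P)$ to an even Jacobi field $U_P$. The bound on the norm gives $|\nabla U_P|\le C$ and $|\nabla^2U_P|\le Ce^{-c|Y|}$. Hence, on the $j$-th end, $\partial_sU_P$ converges exponentially to a constant $a_j$, and $U_P-a_js$ is bounded.

Let $N_j$ be the limiting normal on that end. Green's formula for $U_P$ and the bounded Jacobi fields $N\cdot e$, with $e$ horizontal, gives
$$\sum_ja_jN_j=0 . \tag{6.2}$$

*Step 2: the limit on a wing.* Away from the vertices, $u_q$ converges in $C^1$ on each wing to a function $u_\infty$ on $E$. The groups $G_q$ become dense in $T^d$, so $u_\infty$ is $T^d$-invariant. It vanishes at the vertices, because $|u_q|\le\rho$. By (5.6),
$$J=u_\infty+\langle Z_p,\nu\rangle$$
solves $L_EJ=0$. By elliptic regularity and the ODE, $J$ is smooth on all of $E$.

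Near the $j$-th end of a tower, integrate the Hessian bound along the wing from $s=R\varepsilon$ to a small fixed $s=\delta$. This gives
$$|\partial_su_q(\delta,\varphi)-\partial_su_q(R\varepsilon,\varphi)|\le C\int_{R\varepsilon}^\delta w\,ds\le C(\delta+e^{-R/2}).$$
Let $q\to\infty$, and then $R\to\infty$ and $\delta\to0$. We obtain $\partial_su_\infty(0)=a_j$.

By (2.1) and (5.4), at the vertex we have $\partial_s\langle Z_p,\nu\rangle=-\langle p_P,v_j\rangle\,\partial_\nu\log W$. Hence
$$a_j=\partial_sJ+\langle p_P,v_j\rangle\,\partial_\nu\log W . \tag{6.3}$$

*Step 3: all the limits vanish.* On different wings over the same leg, the fields $J\nu$ have the same boundary value. By (N2) they coincide. By (6.2) and (6.3), $p$ and the fields $J\nu$ form a $\sigma$-invariant Jacobi field of the network. Condition (N4) now gives $p=0$, $u_\infty=0$ and $a_j=0$.

Each $U_P$ is therefore bounded. By Lemma 4.1, $U_P=N\cdot e$ with $e$ horizontal. Since $\Pi u_q\to0$, we have $\int\zeta\,(N\cdot e)^2=0$. By analyticity, $U_P=0$.

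*Step 4: the contradiction.* Since $p_q\to0$, we have $\|Lu_q\|_{\mathcal Y}\to0$. Since $u_\infty=0$ and $|u_q|\le\rho$, we have $\sup|u_q|\to0$. Since $U_P=0$, the $\mathcal X$-norm of $u_q$ on $\{\rho\le R'\varepsilon\}$ tends to zero for each fixed $R'$.

Lemma 6.1 and (6.1) now give
$$\limsup_{q\to\infty}\|u_q\|_{\mathcal X}\le CRe^{-R/2}$$
for every $R\ge R_0$. So $\|u_q\|_{\mathcal X}+|p_q|\to0$, a contradiction. ∎

## 7. Proof of Theorem 2.1

**Existence.** A constant $H$ has $\|H\|_{\mathcal Y}\le|H|$. By Lemmas 5.2 and 5.3 and Proposition 6.2, the inverse function theorem applies to $(u,p)\mapsto(\mathcal H(u,p),\Pi u)$ with constants independent of $q$. So there is $H_0>0$ such that, for $|H|\le H_0$ and large $q$, the equations $\mathcal H(u,p)=H$ and $\Pi u=0$ have a solution with
$$\delta:=\|u\|_{\mathcal X}+|p|\le C(\varepsilon+|H|). \tag{7.1}$$
By elliptic regularity, $F_{u,p}$ parametrizes a smooth immersed hypersurface $M_q$ of constant mean curvature $H$.

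Near a vertex, after rescaling by $\lambda^{-1}$, a piece of $M_q$ is $C^2$-close to a fixed nonflat piece of $\mathcal T_P\times\mathbb R^{d-1}$, with error $O(\delta+\varepsilon)$. After decreasing $H_0$, this gives $\max|A|\ge cq$.

If $H=0$, then (5.5) and (7.1) give $\operatorname{Vol}(M_q)=(1+O(\varepsilon))\operatorname{Vol}(\Sigma_q)$. This tends to $\sum m_e\operatorname{Vol}(E_e)$. By Lemma 5.1, it only remains to show that $F_{u,p}$ is injective.

**Embeddedness when all multiplicities are one.** The towers are embedded, the wings are graphs, and distinct ends of edges leave a vertex in distinct directions. So there are constants $c,C$ such that any $z,z'\in\Sigma_q$ with $|z-z'|\le c\rho(z)$ satisfy one of the following:

- (a) they are joined in $\Sigma_q$ by a path of length at most $C|z-z'|$;
- (b) they lie on different wings over the same leg.

Suppose $F_{u,p}(z)=F_{u,p}(z')$ with $z\ne z'$. Since $\Phi_p$ is a diffeomorphism, $F_{u,0}(z)=F_{u,0}(z')$. The map $F_{u,0}$ moves each point by at most $\delta\rho$, and $\rho$ is uniformly Lipschitz. So $|z-z'|\le C\delta\rho(z)$.

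By (5.5), the differential of $F_{u,0}$ is within $C\delta$ of that of the inclusion. For small $\delta$ this excludes (a). If all multiplicities are one, (b) cannot occur either. After decreasing $H_0$ once more, this proves part (2).

**Embeddedness when $H=0$.** We must exclude (b). Two wings over the same leg are at distance at least $c\varepsilon$. By (7.1), $F_{u,0}$ moves their points by at most $C\varepsilon\rho$. So there is a small $r_1>0$, independent of $q$, such that no double point comes from $\{\rho\le2r_1\}$.

Over $E'=E\cap\{s\ge r_1\}$, the images of the two wings under $F_{u,p}$ are minimal graphs of functions tending to zero in $C^2$. Let $D$ be the difference of these functions. It has no zero on the connected set $\partial E'$, so we may assume $D>0$ there. It solves a linear equation $\tilde LD=0$ whose coefficients converge uniformly to those of $L_E$.

By (N2) there is a smooth function $\psi>0$ on $E$ with $L_E\psi=-1$ and $\psi=1$ on $\partial E$. For large $q$ we have $\tilde L\psi<0$ on $E'$. The strong maximum principle, applied to $D/\psi$, gives $D>0$ on $E'$. Thus the images of the two wings are disjoint, and $M_q$ is embedded. This proves part (1). ∎
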